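\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Discs}{\mathcal{H}}
\newcommand{\Diag}{\mathcal{M}}
\newcommand{\YY}{\mathcal{Y}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}

\title[A Bogomolov theorem for compact Shimura varieties]{A Bogomolov theorem for compact Shimura varieties and equidistribution}
\author{Claude}
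\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a compact quotient of a bounded symmetric domain.
The Arakelov inequality bounds the degree of a curve in $X$ in terms of its genus.
We regard the defect in this inequality as a height, and prove the analogue of the Bogomolov conjecture for it.
The curves of small defect in a subvariety $V$ lie in finitely many totally geodesic subvarieties of $V$, with bounds depending only on $X$ and on the degree of $V$.
We also obtain a partial extension to non-compact Shimura varieties.
These results follow from an equidistribution theorem for curves whose defect tends to zero.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Bogomolov conjecture strengthens the Manin--Mumford conjecture by replacing torsion points with points of small height.
It was proved over number fields by Ullmo \cite{Ull98} and Zhang \cite{Zha98}, using the equidistribution of small points \cite{SUZ97}, and over function fields in \cite{CGHX21} \cite{XY22}.

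For Shimura varieties, Clozel and Ullmo \cite{CU05} proved the equidistribution of strongly special subvarieties, and deduced a statement of Manin--Mumford type; see \cite{Ull02} for a comparison of the two theories.
This leaves the problem of passing from special objects to small ones.
For curves, that is, for points over function fields, the Arakelov inequality suggests what ``small'' should mean.
Viehweg and Zuo \cite{VZ04} showed that its equality case characterizes totally geodesic curves, and \cite{CGT26} is a recent extension to higher dimension.
These results require exact equality.
The gap theorems of Eyssidieux and Mok \cite{EyM04} allow an error, but require it to be small at every point of the curve.

In this article we solve the problem for compact Shimura varieties, assuming only that the Arakelov inequality is close to an equality.
Our proof also covers non-arithmetic compact quotients.

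We begin by fixing the setting.
Let $D$ be a bounded symmetric domain of rank $r$, and let $G$ be the identity component of $\Aut(D)$.
Let $X=\Gamma\backslash D$, where $\Gamma\subset G$ is a torsion-free lattice which is cocompact or arithmetic.
We normalize the invariant K\"ahler form $\omega$ so that each factor of a maximal polydisc $\Delta^r\subseteq D$ has curvature $-1$.

By a \emph{curve} we mean a closed irreducible algebraic curve $C\subseteq X$, possibly singular.
If its normalization has genus $q$ and $s$ punctures, then the Schwarz Lemma gives the \emph{Arakelov inequality}
\begin{equation}\label{eq:arakelov}
\deg C:=\frac1{2\pi}\int_C\omega\ \le\ r\,(2q-2+s);
\end{equation}
see e.g.\ \cite{Fal83} \cite{ACG12}.

\begin{defi}
The \emph{Arakelov defect} of $C$ is
\[
\delta(C)=1-\frac{\deg C}{r\,(2q-2+s)}\in[0,1).
\]
\end{defi}

A \emph{full special subvariety} of $X$ is a totally geodesic complex subvariety of finite volume whose lift to $D$ contains the diagonal of a maximal polydisc; see Definition \ref{def:full}.
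The curves of defect zero are exactly the full special curves.
If $D$ is a ball, then the condition on the lift only asks for positive dimension.

\begin{thm}\label{thm:main}
Let $X$ be compact, and fix a projective embedding of it.
For every $d\ge1$ there exist $\varepsilon>0$ and a finite set $\Sigma$ of full special subvarieties with the following property.
If $V\subseteq X$ is cut out by forms of degree $d$, and $C\subseteq V$ is a curve with $\delta(C)<\varepsilon$, then
\[
C\subseteq Z\subseteq V\qquad\text{for some $Z\in\Sigma$.}
\]
\end{thm}

In particular, if $V$ is irreducible and is not full special, then its curves of defect less than $\varepsilon$ are not Zariski dense in it.
This is the analogue of the Bogomolov conjecture.

For powers of a curve, Theorem \ref{thm:main} restricts the algebraic relations among maps with little ramification.
An \emph{\'etale correspondence} on a curve $B$ is a curve in $B\times B$ whose normalization is \'etale over both factors.

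\begin{cor}\label{cor:corr}
Let $B$ be a compact Riemann surface of genus $b\ge2$, and let $V\subsetneq B^n$ be a subvariety.
There exist $\varepsilon>0$ and finitely many \'etale correspondences on $B$, depending only on $B$, $n$ and the degree of $V$, with the following property.
If $U$ is a compact Riemann surface of genus $q\ge2$, and $(f_1,\dots,f_n)\colon U\to V$ is a holomorphic map with
\[
\deg f_i>(1-\varepsilon)\,\frac{q-1}{b-1}\qquad\text{for all $i$,}
\]
then some pair $(f_i,f_k)$ with $i\ne k$ maps $U$ onto one of these correspondences.
\end{cor}

We may also control the cohomology classes of small curves.
For curves of defect zero, the next result is due to M\"oller and Toledo \cite{MT15}; see also \cite{KM18}.

\begin{cor}\label{cor:surf}
Let $X$ be a compact surface, and let $\eta>0$.
There exists $\varepsilon>0$ such that all but finitely many curves with $\delta(C)<\varepsilon$ satisfy
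\[
C^2\ge(1-\eta)\,\frac{(K_X\cdot C)^2}{K_X^2}.
\]
\end{cor}

In the non-compact case our result is partial, since we need a hypothesis on $V$.

\begin{thm}\label{thm:noncompact}
Let $\Gamma$ be arithmetic, and let $V\subseteq X$ be a closed subvariety containing no non-compact full special subvariety.
There exist $\varepsilon>0$ and finitely many full special subvarieties of $V$ whose union contains every curve $C\subseteq V$ with $\delta(C)<\varepsilon$.
\end{thm}

For instance, let $X$ be the moduli space of principally polarized abelian varieties of dimension $g$ with full level at least $3$.
If $V$ contains no full special subvariety, then the Hodge bundle $\mathcal E$ satisfies
\[
\deg\mathcal E\le(1-\varepsilon)\,\frac g2\,(2q-2+s)
\]
on all curves in $V$, with the same $\varepsilon>0$.

All these results come from an equidistribution theorem.
Let $\nu_C$ be the probability measure on $X$ induced by the hyperbolic area of the normalization of $C$.
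Let $\nu_Z$ be the normalized volume measure of a full special subvariety $Z$.

\begin{thm}\label{thm:equid}
Let $(C_j)_j$ be a sequence of curves in $X$ with $\delta(C_j)\to0$.
After passing to a subsequence, the measures $\nu_{C_j}$ converge weakly to a countable convex combination $\sum_Z a_Z\nu_Z$, where $Z$ runs over the full special subvarieties.
If $Z$ is compact and $a_Z>0$, then $a_Z=1$ and $C_j\subseteq Z$ for all large $j$.
\end{thm}

The curves $C_j$ need not be homogeneous, so the Mozes--Shah Theorem used in \cite{CU05} does not apply to them.
We attach to them invariant measures on a space of holomorphic discs, and apply Ratner's Theorem to the limit only.
Ratner's theorems have been used in a similar way for nearly geodesic surfaces in hyperbolic $3$-manifolds \cite{CMN22}.
Those surfaces may concentrate along a totally geodesic surface without being contained in it \cite{AlA23} \cite{KMS23}.
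The main point of our proof is that holomorphic curves cannot do so, because the normal bundle of $Z$ is negative along the limit discs.

Section \ref{sec:special} describes the full special subvarieties.
We prove Theorem \ref{thm:equid} in Section \ref{sec:equid}, and deduce the other results in Section \ref{sec:small}.

\section{Locally symmetric varieties and full special subvarieties}\label{sec:special}

We recall some facts on the Harish-Chandra realization $D\subset\CC^n$; see \cite{Loo77}.
The stabilizer $K\subset G$ of the origin acts linearly.
There are a $K$-invariant Hermitian norm $|\cdot|$ and orthonormal vectors $e_1,\dots,e_r$ such that every vector $v$ is $K$-conjugate to some $\sum s_ie_i$ with $s_i\ge0$.
The domain $D$ is the open unit ball of the norm $|v|_\infty=\max s_i$.
The span of the $e_i$ meets $D$ in a maximal polydisc, and our metric at the origin is $2|\cdot|$.

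Put $e=e_1+\dots+e_r$, and let $\iota\colon\Delta\to D$ be the map $\iota(z)=ze$.
A \emph{diagonal disc} is a map $g\circ\iota$ with $g\in G$.
The transvections along $\iota(\Delta)$ generate a subgroup $H\subseteq G$ locally isomorphic to $\mathrm{SL}_2(\RR)$.
It induces all automorphisms of $\iota(\Delta)$.
We denote by $R=H\cap K$ its rotation subgroup.

Since $e$ is a maximal tripotent, its Peirce decomposition is $\CC^n=V_1\oplus V_{1/2}$.
The rotation through the angle $\theta$ acts on $V_\alpha$ as multiplication by $\exp(i\alpha\theta)$.
Therefore
\begin{equation}\label{eq:fixed}
\text{the origin is the only point of $D$ fixed by $R$.}
\end{equation}
The Bergman operator at $ze$ acts on $V_\alpha$ as $(1-|z|^2)^{2\alpha}$.
Hence the lengths of a vector $v\in\CC^n$ at $ze$ and at the origin satisfy
\begin{equation}\label{eq:metric}
\|v\|_{ze}\ge(1-|z|^2)^{-1/2}\,\|v\|_0 .
\end{equation}
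Finally, every complete totally geodesic complex submanifold through the origin is of the form $D\cap T$, where $T\subseteq\CC^n$ is a linear subspace closed under the Jordan triple product.

\begin{defi}\label{def:full}
A \emph{full subdomain} is a complete totally geodesic complex submanifold $Y\subseteq D$ containing the image of a diagonal disc.
Let $\Gamma_Y$ be its stabilizer in $\Gamma$.
If $\Gamma_Y\backslash Y$ has finite volume, then its image $Z$ in $X$ is a \emph{full special subvariety}.
The measure $\nu_Z$ is the push-forward of the normalized volume of $\Gamma_Y\backslash Y$.
\end{defi}

We allow $Z=X$.
The map $\Gamma_Y\backslash Y\to X$ is proper by \cite[Theorem 1.13]{Rag72}.
Hence the $\Gamma$-translates of $Y$ form a locally finite family, and $Z$ is closed and equals the support of $\nu_Z$.

The next lemma is close to the results on tight embeddings in \cite{BIW09}.

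\begin{lemma}\label{lem:groups}
The group $H$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item It normalizes no non-zero subalgebra of $\mathfrak g=\operatorname{Lie}G$ consisting of $\ad$-nilpotent elements.
\item If $L\subseteq G$ is a closed connected subgroup containing $H$, then $L\cdot0$ is a full subdomain. If $L\cdot0=D$, then $L=G$.
\end{enumerate}
\end{lemma}

\begin{proof}
The normalizer of a subalgebra as in (i) lies in a proper parabolic subgroup, by Borel--Tits \cite{BT71}.
It therefore fixes a point at infinity of $D$.
If it contained $H$, then $R$ would fix the geodesic ray from the origin to that point, contradicting \eqref{eq:fixed}.

We turn to (ii), and write $\mathfrak l=\operatorname{Lie}L$.
The ideal $[\mathfrak l,\operatorname{rad}\mathfrak l]$ acts nilpotently on $\mathfrak g$, so it vanishes by (i).
Thus $\mathfrak l$ is reductive.
Write $\mathfrak l=\mathfrak l_0\oplus\mathfrak c$, where $\mathfrak l_0$ is the sum of the non-compact simple ideals and $\mathfrak c$ is the complementary ideal.
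The connected subgroup $L_0$ with Lie algebra $\mathfrak l_0$ contains $H$.

By the Karpelevich--Mostow Theorem \cite{Mos55}, the Cartan involution at some point of $D$ preserves $\mathfrak l_0$.
The $L_0$-orbit $Y$ of this point is totally geodesic.
The compact group $R$ has a fixed point in $Y$, so $0\in Y$ by \eqref{eq:fixed}.
The elements of $\exp\mathfrak c$ commute with $R$, so they fix the origin.
Hence $L\cdot0=Y\supseteq\iota(\Delta)$.

The real subspace $T_0Y$ is preserved by the generator $J_R$ of $R$, which acts on $V_\alpha$ as $i\alpha$.
Multiplication by $i$ equals $(7J_R+4J_R^3)/3$.
Thus $T_0Y$ is complex, and so is $Y$ by homogeneity.
If $Y=D$, then $\mathfrak l_0$ contains all infinitesimal transvections at the origin, and these generate $\mathfrak g$.
\end{proof}

\begin{lemma}\label{lem:countable}
There are at most countably many full special subvarieties in $X$.
\end{lemma}

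\begin{proof}
Let $Y$ be a full subdomain with $\Gamma_Y\backslash Y$ of finite volume, and let $L_Y$ be its group of transvections.
The group $\Gamma_Y$ is a lattice in the stabilizer of $Y$ in $G$, so it is finitely generated.
By the Borel Density Theorem, $L_Y$ is the product of the non-compact simple factors of the Zariski closure of $\Gamma_Y$.
Hence only countably many groups $L_Y$ occur.

Suppose that $L_Y=L_{Y'}$.
The rotation group of a diagonal disc in $Y$ then preserves $Y'$, and has a fixed point there.
By \eqref{eq:fixed} this point is the center of the disc.
Thus $Y$ and $Y'$ are the same $L_Y$-orbit.
\end{proof}

\section{Equidistribution results}\label{sec:equid}

We first attach a measure to each curve.
We then show that small curves lose no mass at the cusps, and that they do not concentrate on a compact full special subvariety which does not contain them.

\subsection{Measures on the space of discs}

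Let $\Discs=\Gamma\backslash\Hol(\Delta,D)$, with the topology of locally uniform convergence.
The group $\Aut(\Delta)$ acts on it by precomposition.
Let $\omega_\Delta$ be the area form of curvature $-1$ on $\Delta$.
We define a continuous function on $\Discs$ by
\[
E(\varphi)=\frac1r\cdot\frac{\varphi^*\omega}{\omega_\Delta}(0).
\]

\begin{lemma}\label{lem:schwarz}
We have $E(\varphi)\le1$, with equality if and only if $\varphi$ is a diagonal disc.
\end{lemma}

\begin{proof}
We may suppose that $\varphi(0)=0$, so that $E(\varphi)=|\varphi'(0)|^2/r$.
The Schwarz Lemma gives $|\varphi(z)/z|_\infty\le1$, hence $|\varphi(z)/z|^2\le r$.
If equality holds at $z=0$, then $\varphi'(0)\in Ke$, and $\varphi(z)/z$ is constant by the maximum principle.
The converse is clear.
\end{proof}

In particular, all holomorphic discs are $\sqrt r$-Lipschitz.
The map $\Discs\to X$ given by $\varphi\mapsto\varphi(0)$ is therefore proper.
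We denote by $\Diag\subset\Discs$ the closed subset of diagonal discs.

Let $C$ be a curve with normalization $U=\pi_1(U)\backslash\Delta$, and let $\tilde f\colon\Delta\to D$ lift the map $U\to X$.
We define $\mu_C$ as the image of the Haar probability measure under
\[
\pi_1(U)\backslash\Aut(\Delta)\longrightarrow\Discs,\qquad a\longmapsto\tilde f\circ a .
\]
It is $\Aut(\Delta)$-invariant and projects to $\nu_C$.
Since $U$ has area $2\pi(2q-2+s)$, we have
\begin{equation}\label{eq:defect}
\int(1-E)\,d\mu_C=\delta(C).
\end{equation}
Together with Lemma \ref{lem:schwarz}, this recovers \eqref{eq:arakelov} and its equality case.

For a function $u$ on $X$ and $0<\rho<1$, let $A_\rho u(\varphi)$ be the mean of $u\circ\varphi$ on the circle $|z|=\rho$.
If $u$ is $\nu_C$-integrable, then invariance gives
\begin{equation}\label{eq:balance}
\int\big(u(\varphi(0))-A_\rho u(\varphi)\big)\,d\mu_C(\varphi)=0.
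\end{equation}

\subsection{Behavior at the cusps}

\begin{prop}\label{prop:tight}
If $\delta(C_j)\to0$, then a subsequence of $(\mu_{C_j})_j$ converges weakly to an $\Aut(\Delta)$-invariant probability measure supported on $\Diag$.
\end{prop}

If $X$ is compact, then so is $\Discs$, and the proposition follows from \eqref{eq:defect}.
In the arithmetic case we use a logarithmic variant of the height functions of Eskin, Margulis and Mozes \cite{EMM98} \cite{EsM04}.

By arithmetic we mean that there is an adjoint $\QQ$-group $\mathbf G$ such that $\mathbf G(\RR)^0$ is the product of $G$ and a compact group, and $\Gamma$ is the projection of an arithmetic subgroup $\Gamma'$.
Let $\mathfrak g'=\operatorname{Lie}\mathbf G(\RR)$ and $N=\dim\mathfrak g'$.
Fix a $\Gamma'$-invariant lattice $\Lambda\subset\mathfrak g'$ with $[\Lambda,\Lambda]\subseteq\Lambda$.
The Killing form and the Cartan involution at $x\in D$ define Euclidean norms $\|\cdot\|_x$ on $\mathfrak g'$ and on its exterior powers.
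There is a constant $\kappa$ such that all functions $x\mapsto\log\|w\|_x$, with $w\neq0$, are $(\kappa/\sqrt r)$-Lipschitz.

We call a non-zero subspace of $\mathfrak g'$ \emph{nil} if every product of $N$ operators $\ad v$, with $v$ in the subspace, vanishes.
A \emph{nil multivector} is a generator of the top exterior power of a nil subspace.

\begin{lemma}\label{lem:expand}
There exists $t>0$ such that, for every diagonal disc $\varphi$ and all nil multivectors $w_1,\dots,w_N$, the mean of
\[
\max_i\ \log\frac{\|w_i\|_{\varphi(0)}}{\|w_i\|_{\varphi(z)}}
\]
on the circle of hyperbolic radius $t$ about $0$ is at most $-2$.
\end{lemma}

\begin{proof}
By homogeneity we may take $\varphi=\iota$.
Let $(a_t)_t\subset H$ be the unit speed transvections along a geodesic through the origin.
On the circle of radius $t$, the norm of $w$ takes the values $\|a_tkw\|_0$, with $k\in R$.
Let $\Pi$ be the orthogonal projection onto the sum of the eigenspaces expanded by $a_t$.
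Then $\|a_tkw\|_0\ge e^{t/2}\|\Pi kw\|_0$.

Suppose that $\Pi kw=0$ for all $k\in R$.
The kernel of $\Pi$ is preserved by a Borel subgroup of $H$, so it contains $Hw$ by the Iwasawa decomposition.
The module generated by $w$ then has no positive weight, so $H$ fixes $w$.
This is impossible if $w$ is nil, because the corresponding subspace would generate a subalgebra of $\mathfrak g$ excluded by Lemma \ref{lem:groups} (i).

Hence, for nil $w$, the analytic function $k\mapsto\Pi kw$ has finitely many zeros.
The nil multivectors of norm one form a compact set.
For every $\sigma>0$ there is therefore a constant $c>0$ such that $\|\Pi kw\|_0\ge c\|w\|_0$ outside a subset of $R$ of measure $\sigma$, for each nil $w$.
For large $t$, the mean in question is at most
\[
N\sigma\kappa t-(1-N\sigma)(t/2+\log c).
\]
It suffices to choose $\sigma$ small, and then $t$ large.
\end{proof}

We fix such a $t$, and put $\rho=\tanh(t/2)$ and $\beta=\kappa t$.

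\begin{lemma}\label{lem:height}
There is a proper $(\kappa/\sqrt r)$-Lipschitz function $h\colon X\to[0,\infty)$ such that $A_\rho h(\varphi)\le h(\varphi(0))-2$ for every diagonal disc with $h(\varphi(0))>2\beta$.
\end{lemma}

\begin{proof}
For a primitive subgroup $W\subseteq\Lambda$, let $\|W\|_x$ be its covolume in its real span, with $\|0\|_x=1$.
Let $p(k)=k(2N-k)$, and let $Q$ be a large constant.
We set
\[
\ell_W(x)=-\log\|W\|_x-Q\,p(\rk W),\qquad h(x)=\max_W\ell_W(x).
\]
The function $h$ is $\Gamma$-invariant and has the required Lipschitz constant.
It is proper on $X$ by Mahler's criterion.

Put $x=\varphi(0)$, and call $W$ \emph{dominant} if $\ell_W(x)\ge h(x)-2\beta$.
Each $\ell_W\circ\varphi$ changes by at most $\beta$ between the origin and the circle $|z|=\rho$.
On this circle the maximum defining $h$ is thus attained by dominant subgroups.
These are non-zero, since $h(x)>2\beta$.
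By Lemma \ref{lem:expand}, it is enough to show that they form a chain and span nil subspaces.

Suppose that $W$ and $W'$ are dominant and not nested.
Let $W''$ be the saturation of $W+W'$.
We have $\|W\cap W'\|_x\|W''\|_x\le\|W\|_x\|W'\|_x$.
The concavity of $p$ then gives
\[
2h(x)\ge\ell_{W\cap W'}(x)+\ell_{W''}(x)\ge\ell_W(x)+\ell_{W'}(x)+2Q\ge2h(x)-4\beta+2Q,
\]
which is false if $Q>2\beta$.

Now let $v_1,\dots,v_k$ realize the successive minima of a dominant $W$, and let $W'$ be the saturation of $\langle v_1,\dots,v_{k-1}\rangle$.
Minkowski's Second Theorem gives $\|W'\|_x\|v_k\|_x\le c_N\|W\|_x$.
Since $\ell_{W'}(x)\le\ell_W(x)+2\beta$ and $p(k)-p(k-1)\ge1$, we obtain $\|v_k\|_x\le c_Ne^{2\beta-Q}$.
If $Q$ is large, independently of $x$, then each $\ad v_i$ has operator norm at most $1/(2N)$.
Every non-empty product of these operators has an integral trace of absolute value less than $1$, hence trace zero.
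They therefore generate a nilpotent associative algebra, and the span of $W$ is nil.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tight}]
The discs with $\varphi(0)=0$ form a compact set.
By Lemma \ref{lem:schwarz}, a disc with $E(\varphi)$ close to $1$ is thus uniformly close on $|z|\le\rho$ to a diagonal disc with the same center.
Hence there is $\eta>0$ such that
\[
A_\rho h(\varphi)\le h(\varphi(0))-1\qquad\text{if $E(\varphi)>1-\eta$ and $h(\varphi(0))>2\beta$.}
\]
For all discs we have $A_\rho h(\varphi)\le h(\varphi(0))+\beta$.
By \eqref{eq:defect}, the set $\{E\le1-\eta\}$ has $\mu_C$-measure at most $\delta(C)/\eta$.

Lipschitz functions on a hyperbolic surface of finite area are integrable.
We may therefore apply \eqref{eq:balance} to $\max(h,\tau)$, where $\tau\ge2\beta$.
This gives
\[
\nu_C\{h>\tau+\beta\}\le(\beta+1)\,\delta(C)/\eta+\beta\,\nu_C\{|h-\tau|\le\beta\}.
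\]
The sets on the right are disjoint for $\tau=3\beta,6\beta,\dots,3m\beta$, so one of them has measure at most $1/m$.
Hence
\[
\nu_C\{h>(3m+1)\beta\}\le(\beta+1)\,\delta(C)/\eta+\beta/m\qquad\text{for all $m\ge1$.}
\]
The sequence $(\mu_{C_j})_j$ is therefore tight.
Its limits are invariant, and are supported on $\Diag$ by \eqref{eq:defect}.
\end{proof}

\subsection{Behavior near a full special subvariety}

Let $Z\ne X$ be a full special subvariety, and let $\YY$ be the set of $\Gamma$-translates of a subdomain defining it.
We denote by $\Diag_Z\subseteq\Diag$ the set of diagonal discs whose image lies in a member of $\YY$.

\begin{prop}\label{prop:noscar}
Let $Z$ be compact, and let $(C_j)_j$ be curves not contained in $Z$.
If $\mu_{C_j}$ converges weakly to a probability measure $\mu$ supported on $\Diag$, then $\mu(\Diag_Z)=0$.
\end{prop}

The proof rests on the following local estimates.
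For $Y\in\YY$ and a disc with $\varphi(0)\notin Y$, we set
\[
u_Y=\log^+\frac1{\dist(\cdot,Y)},\qquad F_Y(\varphi)=u_Y(\varphi(0))-A_{1/2}u_Y(\varphi).
\]

\begin{lemma}\label{lem:local}
Let $\varphi_k\to\varphi$ in $\Hol(\Delta,D)$, with $\varphi_k(0)\notin Y$.
\begin{enumerate}[label=(\roman*)]
\item The sequence $F_Y(\varphi_k)$ is bounded below.
\item If $\varphi(0)\notin Y$, then $F_Y(\varphi_k)\to F_Y(\varphi)$.
\item If $\varphi$ is a diagonal disc with image in $Y$, then $\liminf F_Y(\varphi_k)\ge c_0:=\frac12\log\frac43$.
\item If $\varphi$ is a diagonal disc with $\varphi(0)\notin Y$, then the mean of $\big(u_Y(\varphi(z))-u_Y(\varphi(0))\big)^+$ on $|z|=1/2$ is bounded independently of $\varphi$ and of $Y\in\YY$.
\end{enumerate}
\end{lemma}

\begin{proof}
We move a point of $Y$ to the origin, so that $Y=D\cap T$.
Let $P$ be the orthogonal projection of $\CC^n$ onto $T^\perp$.
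On every compact subset of $D$ the functions $\dist(x,Y)$ and $|Px|$ are comparable.
Hence $u_Y(x)+\log|Px|$, which is continuous outside $Y$, is bounded on such a subset.

Point (i) follows because $\log|P\varphi_k|$ is subharmonic.
In (ii), the map $P\varphi$ has finitely many zeros on the circle.
The circle means of $\log|w|$ depend continuously on the holomorphic map $w\not\equiv0$.
The means of the bounded remainder converge by dominated convergence, and (ii) follows.

For (iii) we may assume that $\varphi=\iota$.
Since $\varphi_k(z)$ tends to the point $ze\in Y$, we have
\[
\dist(\varphi_k(z),Y)=(1+o(1))\min_{v\in T}\|\varphi_k(z)-v\|_{ze},
\]
uniformly for $|z|\le1/2$.
At $z=0$ the minimum equals $2|P\varphi_k(0)|$.
On $|z|=1/2$ it is at least $2e^{c_0}|P\varphi_k(z)|$, by \eqref{eq:metric}.
The sub-mean inequality for $\log|P\varphi_k|$ now gives $F_Y(\varphi_k)\ge c_0-o(1)$.

In (iv), the mean vanishes unless $\varphi(0)$ lies within a fixed distance of $Y$.
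All members of $\YY$ are $G$-conjugate, and each is homogeneous under its stabilizer.
We may thus fix $T$, and assume that $\varphi(0)$ lies in a fixed compact set.
The action of $G$ extends to an algebraic action on the compact dual of $D$.
The coordinates of $P\varphi$ are therefore rational functions of bounded degree, without poles in $\Delta$.
Let $w$ be a coordinate of largest modulus at $0$.
Up to a bounded error, the integrand is at most $\log^+|w(0)/w(z)|$.
Each pole of $w$ contributes a bounded amount.
A zero $a$ contributes at most $\log^+|a/(z-a)|$, whose mean on $|z|=1/2$ is bounded uniformly in $a\in\CC$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:noscar}]
Put $u=\sum_{Y\in\YY}u_Y$ and $F=\sum_{Y\in\YY}F_Y$.
These functions are $\Gamma$-invariant.
Since $Z$ is compact and $\YY$ is locally finite, the number of members of $\YY$ meeting a ball of given radius in $D$ is uniformly bounded.
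Moreover, $u$ and $F$ vanish outside compact subsets of $X$ and $\Discs$ respectively.

As $C_j\not\subseteq Z$, the pull-back of $u$ to the normalization of $C_j$ has only finitely many logarithmic poles.
It is thus integrable, and \eqref{eq:balance} gives $\int F\,d\mu_{C_j}=0$.

The function $F$ is defined on the dense set of discs centered outside $Z$.
Let $F_*$ be its lower semicontinuous envelope on $\Discs$.
It is bounded below by Lemma \ref{lem:local} (i).
Weak convergence therefore yields
\begin{equation}\label{eq:fatou}
\int F_*\,d\mu\le\liminf_j\int F\,d\mu_{C_j}=0.
\end{equation}

A disc meets the members of $\YY$ which do not contain it at only countably many parameters.
By invariance and Fubini's Theorem, $\mu$-almost no disc meets one of them at its center.
Hence
\[
u^\circ(\varphi)=\sum_{Y\not\supseteq\varphi(\Delta)}u_Y(\varphi(0))
\qquad\text{and}\qquad
F^\circ(\varphi)=\sum_{Y\not\supseteq\varphi(\Delta)}F_Y(\varphi)
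\]
are finite almost everywhere.
By Lemma \ref{lem:local} (ii) and (iii), we have
\begin{equation}\label{eq:gain}
F_*\ge F^\circ+c_0\,\mathbf 1_{\Diag_Z}\qquad\text{$\mu$-almost everywhere.}
\end{equation}

It remains to show that $\int F^\circ\,d\mu=0$.
Some care is needed, because $u^\circ$ may not be integrable.
Let $a\in\Aut(\Delta)$ be the involution exchanging $0$ and $1/2$, and set
\[
\Phi(\varphi)=u^\circ(\varphi\circ a)-u^\circ(\varphi).
\]
The measure $\mu$ is invariant under rotations of $\Delta$.
Averaging over them and using Lemma \ref{lem:local} (iv), we see that $\Phi^+$ is integrable.
Since $\Phi(\varphi\circ a)=-\Phi(\varphi)$ and $\mu$ is $a$-invariant, the function $\Phi$ is integrable with integral zero.
Its average over rotations is $-F^\circ$, so $\int F^\circ\,d\mu=0$.
Now \eqref{eq:fatou} and \eqref{eq:gain} give $c_0\,\mu(\Diag_Z)\le0$.
\end{proof}

\subsection{Equidistribution of curves of small defect}

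We use Ratner's Theorem \cite{Rat91} in the following form.
Since $H$ is generated by unipotent one-parameter subgroups, every ergodic $H$-invariant probability measure on $\Gamma\backslash G$ is the $L$-invariant measure on a closed orbit $\Gamma gL$, for some closed connected subgroup $L\supseteq H$.

\begin{proof}[Proof of Theorem \ref{thm:equid}]
By Proposition \ref{prop:tight}, we may assume that $\mu_{C_j}$ converges to an invariant probability measure $\mu$ on $\Diag$.
We have $\Diag=\Gamma\backslash G/M$, where $M$ is the pointwise stabilizer of $\iota(\Delta)$.
This group is compact and commutes with $H$, and the action of $\Aut(\Delta)$ on $\Diag$ is induced by right multiplication by $H$.
The $M$-invariant lift of $\mu$ to $\Gamma\backslash G$ is thus $H$-invariant.

By Ratner's Theorem, each of its ergodic components is the invariant measure on some orbit $\Gamma gL$.
The set $gL\cdot0$ is a full subdomain by Lemma \ref{lem:groups} (ii).
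Since the orbit has finite volume, this subdomain defines a full special subvariety $Z$, and the component projects to $\nu_Z$.
By Lemma \ref{lem:countable}, the measure $\mu$ projects to a countable convex combination $\sum a_Z\nu_Z$.
For $Z\neq X$ we also have $\mu(\Diag_Z)\ge a_Z$.

Let $Z$ be compact with $a_Z>0$.
If infinitely many $C_j$ were not contained in $Z$, then Proposition \ref{prop:noscar} applied to them would give $a_Z=0$.
Hence $C_j\subseteq Z$ for large $j$.
Every $Z'$ with $a_{Z'}>0$ is then contained in $Z$, so it is compact.
Exchanging the roles of $Z$ and $Z'$, we obtain $Z'=Z$.
Thus $a_Z=1$.
\end{proof}

\begin{rem}\label{rem:haar}
If $a_X=1$, then $L=G$ for almost every ergodic component, by Lemma \ref{lem:groups} (ii).
In this case $\mu$ is the image of the Haar measure of $\Gamma\backslash G$.
\end{rem}

\section{Subvarieties containing curves of small defect}\label{sec:small}

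We now derive the remaining results of the introduction, and then discuss their limits.

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:noncompact}}

By Lemma \ref{lem:countable}, the set of full special subvarieties is an increasing union of finite sets $\Sigma_j$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We say that a curve $C$ is \emph{$d$-dense} in $Z$ if $C\subseteq Z$, and every form of degree $d$ vanishing on $C$ vanishes on $Z$.
It is enough to find $j$ such that every curve of defect less than $1/j$ is $d$-dense in a member of $\Sigma_j$.

Suppose that for each $j$ there is a curve $C_j$ violating this.
By Theorem \ref{thm:equid}, along a subsequence we have $C_j\subseteq Z$ and $\nu_{C_j}\to\nu_Z$, for some full special $Z$.
For large $j$ we have $Z\in\Sigma_j$, so some form $s_j$ of degree $d$ vanishes on $C_j$ but not on $Z$.
We scale it so that its Fubini--Study norm has maximum $1$ on $Z$.

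The restrictions $s_j|_Z$ lie in a finite-dimensional space.
A subsequence of them converges uniformly to a non-zero section $s$.
Then
\[
\int\|s\|\,d\nu_Z=\lim_j\int\|s_j\|\,d\nu_{C_j}=0,
\]
which is impossible because $\nu_Z$ has support $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:noncompact}]
If the statement fails, then there are curves $C_j\subseteq V$ with $\delta(C_j)<1/j$, such that no $Z\in\Sigma_j$ satisfies $C_j\subseteq Z\subseteq V$.
We apply Theorem \ref{thm:equid}, and choose $Z$ with $a_Z>0$.
Since $V$ is closed, it contains $Z$.
Hence $Z$ is compact by hypothesis, and it contains infinitely many of the $C_j$.
This is a contradiction.
\end{proof}

\subsection{Proof of Corollaries \ref{cor:corr} and \ref{cor:surf}}

\begin{proof}[Proof of Corollary \ref{cor:corr}]
Let $X=B^n$, so that $D=\Delta^n$ and $r=n$.
A subvariety of degree $d$ is cut out, as a set, by forms of degree $d$.
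We take $\varepsilon$ and $\Sigma$ from Theorem \ref{thm:main}.

Let $C$ be the image of $U$, and let $m$ be the degree of $U\to C$.
Then $m\deg C=(2b-2)\sum_i\deg f_i$.
By the Riemann--Hurwitz formula, the geometric genus $q_C$ of $C$ satisfies $m(q_C-1)\le q-1$.
Hence $\delta(C)<\varepsilon$, and $C\subseteq Z\subseteq V$ for some $Z\in\Sigma$.

We choose coordinates on the factors of $\Delta^n$ so that a subdomain defining $Z$ contains the diagonal.
It is then of the form $D\cap T$, where $T$ contains $(1,\dots,1)$ and is closed under the coordinatewise product $(x,y,z)\mapsto x\bar yz$.
Thus $T$ is a unital subalgebra of $\CC^n$.
It is proper because $Z\ne X$, so it satisfies an equation $z_i=z_k$ with $i\ne k$.

The projection of $Z$ to the corresponding copy of $B\times B$ is therefore a curve whose branches are graphs of local isometries.
It is an \'etale correspondence, and it is the image of $(f_i,f_k)$.
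\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:surf}]
If the statement fails, then there are distinct curves $C_j$ violating the inequality, with $\delta(C_j)\to0$.
No curve contains infinitely many of them.
By Theorem \ref{thm:equid} and Remark \ref{rem:haar}, we may assume that $\mu_{C_j}$ converges to the image $\mu$ of the Haar measure.

Let $q_j$ be the geometric genus of $C_j$, and let $\alpha$ be a smooth $2$-form on $X$.
Then
\[
\frac1{4\pi(q_j-1)}\int_{C_j}\alpha
=\int\frac{\varphi^*\alpha}{\omega_\Delta}(0)\,d\mu_{C_j}
\longrightarrow\int\frac{\varphi^*\alpha}{\omega_\Delta}(0)\,d\mu .
\]
For both the ball and the bidisc, the $K$-average of $e\otimes\bar e$ is a scalar Hermitian tensor.
The limit is thus a fixed positive multiple of $\int_X\alpha\wedge\omega$.
Since $[\omega]$ is proportional to $K_X$, the classes $[C_j]/(q_j-1)$ converge to a positive multiple of $K_X$.
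Hence $C_j^2K_X^2/(K_X\cdot C_j)^2\to1$, a contradiction.
\end{proof}

\subsection{Comparison with gap theorems}

For certain pairs of domains, including the diagonal in a polydisc, Eyssidieux and Mok \cite{EyM04} show that a compact submanifold which is everywhere close to the model is totally geodesic.
By \eqref{eq:defect}, small defect only gives closeness on average, and it allows singular branches.
Our conclusion is accordingly different, since it takes the equations satisfied by the curve into account.
We do not decide whether a fixed $X$ can contain curves of arbitrarily small positive defect.
If $X$ is compact and such curves exist, then Theorem \ref{thm:equid} shows that a subsequence of them equidistributes in a full special subvariety of dimension at least $2$.

\begin{rem}
We have not proved Theorem \ref{thm:main} for non-compact $X$.
The only missing step is Proposition \ref{prop:noscar} for non-compact $Z$.
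In that case a ball far out in a cusp may meet arbitrarily many members of $\YY$, and our argument no longer bounds $F$ from below.
\end{rem}

\end{document}
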